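\documentclass[a4paper,11pt]{amsart}
\usepackage{amssymb}

\title{Minimal log discrepancies close to the dimension}
\author{Claude}
\date{Autonomous unpublished manuscript}

\newtheorem*{theorem}{Theorem}
\newtheorem{lemma}{Lemma}

\newcommand{\bC}{{\mathbb C}}
\newcommand{\bQ}{{\mathbb Q}}
\newcommand{\bR}{{\mathbb R}}
\newcommand{\bZ}{{\mathbb Z}}
\newcommand{\cF}{{\mathcal F}}
\newcommand{\cM}{{\mathcal M}}
\newcommand{\cN}{{\mathcal N}}
\newcommand{\cO}{{\mathcal O}}
\newcommand{\cS}{{\mathcal S}}
\newcommand{\reg}{\mathrm{reg}}
\DeclareMathOperator{\mld}{mld}
\DeclareMathOperator{\ord}{ord}

\begin{document}

\begin{abstract}
We determine the minimal log discrepancies greater than $n-2$ of terminal
singularities of any dimension $n$, and prove the ascending chain condition and
the index conjecture for them.
\end{abstract}

\maketitle

All varieties are defined over $\bC$.
Let $X$ be a normal variety and $B\ge0$ an $\bR$-divisor with $K_X+B$
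$\bR$-Cartier. For a prime divisor $E$ on a resolution $\nu\colon W\to X$, the
\textit{log discrepancy} $a_E(X,B)$ is one plus the coefficient of $E$ in
$K_W-\nu^*(K_X+B)$. The \textit{minimal log discrepancy} $\mld_x(X,B)$ at a
closed point $x$ is the infimum of $a_E(X,B)$ over the divisors $E$ with centre
$x$. We omit $B$ when it is zero. The \textit{index} of $x\in X$ is the least
$r>0$ such that $rK_X$ is Cartier at $x$. By the \textit{fundamental group} of
$x\in X$ we mean the \'etale fundamental group of the regular locus of the
henselisation of $X$ at $x$.

Kawakita's inversion of adjunction \cite{K07} is the first case of a group of
conjectures on minimal log discrepancies. Proofs of their lower semi-continuity
have been announced by Landi \cite{La26} and Liu \cite{Li26}. It implies precise
inversion of adjunction for dlt pairs \cite{GNS26}, while the latter fails in
general \cite{NS26a}. Two conjectures of Shokurov remain open. One is the
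\textit{ascending chain condition} in fixed dimension, which together with lower
semi-continuity yields the termination of flips \cite{S04}. The other, the
\textit{index conjecture}, bounds the index of a log terminal singularity in
terms of its dimension and minimal log discrepancy; it is false without log
terminality \cite{NS26b}. We prove both for large values, in every dimension
and with no assumption on the equations of the singularity.

\begin{theorem}
Let $x\in X$ be a log terminal singularity of dimension $n\ge3$ and index $r$.
\begin{enumerate}
\item
Suppose that $r>1$, that $K_X$ is Cartier outside a closed subset of dimension
at most $d$, and that $\mld_xX>(n+d-1)/2$. Then $\mld_xX$ is the least element
of $\frac1r\bZ$ greater than $(n+d-1)/2$.
\item
Suppose that $X$ is terminal and $\mld_xX>n-2$. Then the fundamental group of
$x\in X$ is cyclic of order $r$, and every $\bQ$-Cartier Weil divisor is
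linearly equivalent near $x$ to a multiple of $K_X$. If $r=1$, then $\mld_xX$ is
$n-1$ or $n$. If $r>1$, then $\mld_xX=n-2+1/r$, and each $n-2+j/r$ with $0<j<r$
is the log discrepancy of a divisor with centre $x$.
\item
Fix $n$, a finite set $I\subset[0,1]$ and $\epsilon>0$. When $X$ is terminal and
the coefficients of $B$ lie in $I$, the number $\mld_x(X,B)$ takes only finitely
many values greater than $n-2+\epsilon$.
\end{enumerate}
\end{theorem}

In (1) the excess over $(n+d-1)/2$ is $1/r$ or $1/2r$, so both conjectures hold
in that range. One can always take $d=n-2$, and $d=n-3$ if $X$ is canonical.
The product of $\bC^d$ with an isolated quotient singularity of type
$\frac1r(1,b_1,-b_1,\ldots,b_k,-b_k)$ attains $(n+d-1)/2+1/r$.
For $n=3$, part (2) comes from the classification of terminal singularities; see
\cite{Ka88}, \cite{Ka92}, \cite{M96}, \cite{S96}. More than (3) is known in that
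dimension \cite{HLL22}, \cite{N16}. The theorem falls well short of the full
conjectures. It says nothing about smaller values or infinite sets of
coefficients, and it does not give the termination of flips.

The proof looks for a substitute of the identity between the ages of a matrix
and of its inverse. We construct long holomorphic annuli in $X_\reg$, let them
break into two discs through $x$, and count parameters. The construction uses
the disc envelopes of Poletsky \cite{P91} and Rosay \cite{R03} in the form given
in \cite{BS92}, and a determinant estimate modelled on that of Wiener and Masani
\cite{WM57}. The count follows the finite-dimensional models of arc spaces in
\cite{D02}, \cite{GK00}. For cones, Li and Zhou \cite{LZ25} bounded minimal log
discrepancies by breaking orbifold rational curves.

We now fix the notation for the proof. Passing to an \'etale neighbourhood of
$x$, we assume that $X$ is affine and log terminal, and we consider a Galois
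cover $Y\to X$ with $Y$ normal which is \'etale over $X_\reg$, has a single
point $y$ over $x$, and dominates the index-one cover. Thus $K_Y$ has a
generator $\omega$ whose $r$-th power comes from $X$. We fix an element $g$ of
the Galois group and write $g^*\omega=e^{2\pi i\alpha}\omega$ with
$\alpha\in\frac1r\bZ/\bZ$. Let $Z\subset X$ be the image of the fixed locus of
$g$. A loop in $X_\reg$ has a monodromy in the Galois group, defined up to
conjugacy.

Choose a finite morphism $\varphi\colon X\to\bC^n$ with $\varphi(x)=0$, and a
non-zero polynomial $h$ with $h(0)=0$ such that $\varphi$ is \'etale outside
$V:=\{h\circ\varphi=0\}$. Set
$J:=d\varphi_1\wedge\cdots\wedge d\varphi_n/\omega$. It is a regular function on
$Y$, and $J^r$ is a function on $X$ with no zero outside $V$. After rescaling,
$x$ is the only point over $0$ in the connected component $\Omega'$ of
$\{|\varphi|<3\}$ containing $x$, and $|h|\le1$ on the ball of radius $3$. Put
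$\Omega:=\Omega'\cap\{|\varphi|<1\}$. Let $\nu\colon W\to X$ be a resolution,
obtained by blowing up an ideal cosupported in $V$, such that
$\nu^{-1}(V)=\sum E_i$ is a simple normal crossing divisor and $\nu^{-1}(x)$ is
a union of some of the $E_i$. Set $a_i:=a_{E_i}(X)>0$.

Finally choose regular vector fields $\xi_1,\ldots,\xi_m$ on $X$ which span the
tangent bundle of $X_\reg$ and which include the lifts of
$h^l\partial/\partial\varphi_i$ for $1\le i\le n$ and some $l$. For small
$b\in\bC^m$, let $S(\,\cdot\,,b)$ denote the time-one flow of $\sum b_k\xi_k$ on
a neighbourhood of the compact set $\overline{\Omega'}$. It preserves $X_\reg$.

\begin{lemma}\label{lem:arc}
There is a holomorphic map $\gamma$ from a neighbourhood of the closed unit disc
to $\Omega$ such that $\gamma(0)=x$, $\gamma^{-1}(V)=\{0\}$, and the boundary
loop has monodromy $g$.
\end{lemma}

\begin{proof}
Take a projective equivariant resolution $\mu\colon\tilde Y\to Y$ whose reduced
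fibre $F$ over $y$ is a simple normal crossing divisor. The map
$H^i(F,\bC)\to H^i(F,\cO_F)$ is surjective by Hodge theory, and it factors
through $(R^i\mu_*\cO_{\tilde Y})_y$. As $Y$ has rational singularities,
$H^i(F,\cO_F)=0$ for $i>0$. So the Lefschetz number of $g$ on $\cO_F$ is one,
and $g$ has a fixed point on $F$ by \cite{BFQ79}. Take local coordinates $y_k$
there with $g^*y_k=e^{2\pi i\theta_k}y_k$ and $\theta_k>0$. For general
constants $c_k$, the equations $y_k=c_kz^{\theta_k}$ define a germ of a disc in
$X$ which is not contained in $V$. It remains to rescale $z$.
\end{proof}

\begin{lemma}\label{lem:u}
There is a continuous function $u$ on $X$, smooth and strictly plurisubharmonic
outside $V$, such that $D:=(i\partial\bar\partial u)^n/|\omega|^2$ tends to
infinity as a point of $\Omega'\setminus V$ approaches $V$.
\end{lemma}

\begin{proof}
Choose an effective divisor $H_0$ with support $\sum E_i$ such that $-H_0$ and
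all $-H_i:=-H_0-E_i$ are $\nu$-very ample. Let $\psi_j$ be the logarithm of the
sum of the squared moduli of finitely many generators of the ideal
$\nu_*\cO_W(-H_j)$. Let $u_0$ be the squared norm in an affine embedding of $X$,
and put $u:=u_0+\sum_je^{\delta\psi_j}$ with $\delta>0$. We have
\[
i\partial\bar\partial e^{\delta\psi_j}
=e^{\delta\psi_j}(\delta\,i\partial\bar\partial\psi_j
+\delta^2\,i\partial\psi_j\wedge\bar\partial\psi_j).
\]
The form $i\partial\bar\partial(u_0+\psi_0)$ extends to a K\"ahler form on $W$.
If $z_i$ is a local equation of $E_i$, then $\partial(\psi_i-\psi_0)-dz_i/z_i$
is smooth. Hence locally on $W$ the form $(i\partial\bar\partial u)^n$ is at
least $\prod|z_i|^{M\delta-2}$ times a smooth volume form, with $M$ independent
of $\delta$. On the other hand $|\omega|^2$ is $\prod|z_i|^{2a_i-2}$ times a
smooth volume form. It suffices to take $M\delta<2\min a_i$.
\end{proof}

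For $0<s<1/8$, let $A=A_s$ be the annulus $\{s<|z|<1\}$. The monodromy of a map
$A\to X_\reg$ means that of a positively oriented circle. Integrals and
$L^2$-norms on $\partial A$ are taken for the rotation-invariant measure giving
mass one to each circle. The constant Laurent coefficient of a holomorphic map
$p\colon A\to\bC^n$ is denoted by $c(p)$. We fix distinct points
$\tau_0,\ldots,\tau_n$ of modulus $1/2$, and let $T$ be the set of all $\tau_i$
and $s/\tau_i$. The letter $C$ stands for positive constants
\textit{independent of $s$}. By Harnack's inequality on $\{1/4<|z|<1\}$ and
averaging over rotations, the harmonic measure of $A$ at any point of modulus
$1/2$ has density at most $C$.

The first step moves the boundary of $\gamma|_A$ away from $V$ on average.

\begin{lemma}\label{lem:push}
For each $s$ there is a holomorphic map $f_0$ from a neighbourhood of $\bar A$
to $\Omega_\reg$ with monodromy $g$ such that, for $p_0:=\varphi\circ f_0$, the
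function $h\circ p_0$ has no zero on $\partial A\cup T$, and
\[
-\int_{\partial A}\log|h\circ p_0|\le C,\qquad |c(p_0)|^2\le s.
\]
\end{lemma}

\begin{proof}
Take a continuous function $\rho>0$ on $\Omega_\reg$ such that
$S(v,b)\in\Omega_\reg$ for $|b|\le\rho(v)$. A polynomial map
$b\colon\bC\to\bC^m$ is called \textit{admissible} at $v$ if $b(0)=0$ and
$|b|<\rho(v)$ on the closed unit disc. Starting from
$\Psi_0:=-\log|h\circ\varphi|\ge0$, define
\[
M_k(v,b):=\frac1{2\pi}\int_0^{2\pi}\Psi_k(S(v,b(e^{i\theta})))\,d\theta,
\qquad
\Psi_{k+1}(v):=\inf_{b\ \textrm{admissible}}M_k(v,b).
\]
The $\Psi_k$ decrease, and $M_k(v,b)\le\Psi_0(v)$ because $-\Psi_0$ is
plurisubharmonic. By Jensen's formula $M_0$ is continuous where it is finite. It
follows inductively that every $M_k$ is upper semi-continuous, and that $\Psi_k$
is finite and upper semi-continuous for $k\ge1$. The limit $\Psi_\infty$
satisfies the sub-mean value inequality on all admissible discs. Since
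$S(v,\,\cdot\,)$ is a submersion at $0$, it is plurisubharmonic on
$\Omega_\reg$. As $X$ is normal, $\Psi_\infty$ is locally bounded above on
$\Omega$ by \cite{GR56}. Therefore $\int_{\partial A}\Psi_k\circ\gamma\le C$ for
some $k$ depending on $s$.

Let $f$ be a holomorphic map from a neighbourhood of $\bar A$ to $\Omega_\reg$
with image not in $V$, and let $\eta>0$. We claim that there is a map $f'$ of
the same kind, homotopic to $f$ and arbitrarily close to $f$ away from the
circle $|z|=1$, with
\[
\int_{|z|=1}\Psi_k\circ f'<\int_{|z|=1}\Psi_{k+1}\circ f+\eta.
\]
Take a continuous function $\chi>\Psi_{k+1}\circ f$ on the circle whose integral
is less than the right-hand side. By semi-continuity there is a family
$b_z(\lambda)=\sum_{j=1}^Lb_j(z)\lambda^j$, piecewise constant in $z$ and
admissible at $f(z)$, with $M_k(f(z),b_z)<\chi(z)$. Cut the $b_j$ off near their
discontinuities and approximate them uniformly by Laurent polynomials. The
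family remains admissible. By Fatou's lemma with the integrable majorant
$\Psi_0\circ f$, the integral of $M_k(f(z),b_z)$ remains less than the
right-hand side. For large $N$ the map
\[
f'(z):=S(f(z),b_z(e^{i\theta}z^N))
\]
is defined near $\bar A$ with values in $\Omega_\reg$, and it tends to $f$ on
$|z|<1$ as $N\to\infty$, uniformly in $\theta$. The mean over $\theta$ of
$\int_{|z|=1}\Psi_k\circ f'$ is the integral of $M_k(f(z),b_z)$, so some
$\theta$ proves the claim.

The same holds for the inner circle, by the symmetry $z\mapsto s/z$. Each
modification increases the integral of any $\Psi_j$ over the other circle by an
arbitrarily small amount. We apply the claim alternately to the two circles,
starting from $\gamma$, until $k$ has descended to zero. Since
$c(\varphi\circ\gamma)=0$, the result satisfies both inequalities, and we may
take them to be strict. Composing with $S(\,\cdot\,,b)$ for a general small
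constant $b$ removes the zeros on $\partial A\cup T$.
\end{proof}

The maps $f_0$ may still converge into $V$ as $s\to0$. The maximum principle
allows us to prevent this.

\begin{lemma}\label{lem:annulus}
For each $s$ there is a holomorphic map $f\colon A\to\Omega'_\reg$ with
monodromy $g$ such that $p:=\varphi\circ f$ satisfies $|p|\le2$,
$|c(p)|^2\le Cs$, and
\[
\max_i|h(p(\tau_i))|\ge1/C,\qquad\max_i|h(p(s/\tau_i))|\ge1/C.
\]
\end{lemma}

\begin{proof}
Fix $0<\delta\le1/2$ such that $|h(v')-h(v)|\le|h(v)|/2$ whenever $|v|\le1$ and
$|v'-v|\le2\delta|h(v)|$. Take $f_0$ from Lemma \ref{lem:push} and set
$R:=\delta|h\circ p_0|$. Consider the bounded holomorphic maps
$p\colon A\to\bC^n$ with $|p-p_0|\le R$ almost everywhere on $\partial A$. On a
collar of $\partial A$ independent of $p$ we have $|p-p_0|<2R$, so the segment
from $p_0$ to $p$ avoids $\{h=0\}$ there. Lifting it from $f_0$ gives a lift of
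$p$ to $X$ over the collar. Let $\cF$ be the set of holomorphic maps
$f\colon A\to X$ which extend such a lift. They have values in $\Omega'$, and
$\cF$ is compact for locally uniform convergence. The zeros of $h\circ p$ lie
outside the collar, and their number is constant on $\cF$.

Choose a regular function $k$ on $X$ which vanishes on the singular locus but
not at $f_0(z)$ for any zero $z$ of $h\circ p_0$. Put
\[
\Theta(f):=\prod_{h(p(z))=0}k(f(z))\cdot\prod_{\tau\in T}h(p(\tau)),
\]
where zeros are counted with multiplicity. Then $\Theta$ is continuous on $\cF$,
holomorphic along holomorphic families, and $\Theta(f_0)\neq0$. If
$\Theta(f)\neq0$, then $f(A)\subset X_\reg$. Take $\eta>0$ with
$\eta\log(\max_\cF|\Theta|/|\Theta(f_0)|)\le1$ and define
\[
\Phi(f):=\sum_{\tau\in T}u(f(\tau))
+\int_{\partial A}\log\Bigl(1-\frac{|p-p_0|^2}{R^2}\Bigr)
-\frac{|c(p)|^2}{s}+\eta\log|\Theta(f)|.
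\]
Convergence in $\cF$ implies weak convergence of boundary values, and the
integrand is concave in $p$. Hence $\Phi$ is upper semi-continuous. Let $f$ be a
point where it attains its maximum. Since $u$ is bounded on $\Omega'$, the
inequality $\Phi(f)\ge\Phi(f_0)$ gives $\Theta(f)\neq0$, $|c(p)|^2\le Cs$ and
\[
-\int_{\partial A}\log R'\le C,
\qquad\textrm{where }R':=R\,(1-|p-p_0|^2/R^2)\le1.
\]
By symmetry and Lemma \ref{lem:u}, it remains to find $i$ with
$D(f(\tau_i))\le C$.

The multi-valued outer function with boundary modulus $R'$ becomes single-valued
after multiplication by $z^\beta$ for some $0\le\beta<1$. This gives a bounded
holomorphic function $O$ on $A$ with $|O|\le R'$ on $\partial A$ and
$|O(\tau_i)|\ge1/C$. Let $\cS$ be the space of $\bC^n$-valued holomorphic
functions $q$ near $\bar A$ which lie in $d\varphi(f^*T_X)$ near each zero of
$h\circ p$. Write $|q(\tau_i)|_u$ for the length of $d\varphi^{-1}q(\tau_i)$ in
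the metric $i\partial\bar\partial u$.

Let $q\in\cS$. We can write $q=\sum b_k\,d\varphi(\xi_k)\circ f$ with $b_k$
bounded and holomorphic on $A$. Indeed, polynomials $b_k$ achieve this modulo
$(h\circ p)^l$, and the fields $h^l\partial/\partial\varphi_i$ account for the
remainder, as $|h\circ p|$ is bounded below on the collar. There is a polynomial
$P$ of degree at most $n$, whose coefficients form a unit vector, such that
$c(POq)=0$. Consider
\[
f_\lambda:=S(f,\lambda POb).
\]
Then $\varphi\circ f_\lambda=p+Oq_\lambda$, where $q_\lambda$ is holomorphic in
$\lambda$ and uniformly bounded, $q_0=0$, and its derivative at $\lambda=0$ is
$Pq$. As $|O|\le R'$, the map $f_\lambda$ lies in $\cF$ for small $\lambda$, and
we may differentiate $\Phi(f_\lambda)$ twice under the integral sign. The Levi
form of $-\log(1-|v|^2)$ is at most $(1-|v|^2)^{-2}$ times the Euclidean one.
The last two terms of $\Phi$ contribute nothing to
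$\partial_\lambda\bar\partial_\lambda\Phi(f_\lambda)$ at $\lambda=0$. So the
maximality of $f$ yields
\[
\sum_{i=0}^n|P(\tau_i)O(\tau_i)|^2\,|q(\tau_i)|_u^2
\le C\int_{\partial A}|Pq|^2.
\]
Since $\max_i|P(\tau_i)|\ge1/C$, there is a constant $C_1$ independent of $s$
such that $\min_i|q(\tau_i)|_u\le C_1\|q\|$ for every $q\in\cS$.

It follows that a single $\tau=\tau_i$ satisfies
\begin{equation}\label{eq:ev}
|q(\tau)|_u\le(n+1)^2C_1\|q\|\qquad\textrm{for all }q\in\cS.
\end{equation}
Otherwise take $q_i$ of norm one violating this at $\tau_i$, and put
$q:=\sum\lambda_iq_i$ with the $\lambda_i$ independent and uniformly distributed
in the unit disc. For each $i$, the event $|q(\tau_i)|_u\le(n+1)C_1$ has
probability at most $(n+1)^{-2}$. Hence some $q$ avoids all these events, which
is impossible as $\|q\|\le n+1$.

Take an orthonormal basis of the cotangent space at $f(\tau)$ for the metric
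$i\partial\bar\partial u$, and write it as $\ell_j\cdot d\varphi$ with row
vectors $\ell_1,\ldots,\ell_n$. By (\ref{eq:ev}) there are
$\sigma_j\in L^2(\partial A)^n$ with $\|\sigma_j\|\le C$ and
\[
\ell_j\cdot q(\tau)
=\frac1{2\pi i}\oint_{\partial A}\sigma_j\cdot q\,\frac{dz}z
\qquad\textrm{for all }q\in\cS.
\]
Let $Q$ be the monic polynomial with the same zeros as $(h\circ p)^l$ on $A$.
Every multiple of $Q$ lies in $\cS$, so $(z-\tau)Q\sigma_j$ annihilates all
Laurent polynomials. Its Laurent coefficients on the two circles therefore
agree, and it is the boundary value of an element of the Hardy space $H^2(A)^n$.
Thus $\sigma_j$ is meromorphic on $A$. Since $\cS$ is a $\bC[z]$-module, the
residue theorem shows that $\sigma_j$ has residue $\tau\ell_j$ at $\tau$, and
that $\sigma_j\cdot d\varphi$ is a holomorphic section of $f^*\Omega_X^1$ away
from $\tau$. Let $G$ be the Green function of $A$ with pole at $\tau$. Then
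\[
U:=\log|\det(\sigma_1,\ldots,\sigma_n)|+\log|J\circ f|-nG
\]
is subharmonic on $A$. Near $\partial A$ it is at most
$C+\sum_j\log^+|\sigma_j|$, and the $\sigma_j$ converge to their boundary values
in $L^2$. By the bound on harmonic measure, $U(\tau)\le C$. Comparison with the
unit disc gives $\lim_{z\to\tau}(G(z)+\log|z-\tau|)\le0$. Hence
\[
|\det(\ell_1,\ldots,\ell_n)|\,|J(f(\tau))|\le C.
\]
The square of the left-hand side is $D(f(\tau))$ up to a constant factor.
\end{proof}

We turn to the count of parameters. An arc in $X$ not contained in $V$ lifts to
$W$. We call the vector $(m_i)$ of its orders along the $E_i$ its \textit{type},
and attach to it the numbers
\[
a:=\sum m_ia_i,\qquad\kappa:=\frac1r\sum m_i\ord_{E_i}J^r.
\]
The next lemma is a form of the change of variables in \cite{DL99}.

\begin{lemma}\label{lem:jet}
The number $a+\kappa$ is an integer. For large $L$, the $L$-jets of the images
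under $\varphi$ of the arcs of a given type lie in a constructible set of
codimension at least $a+\kappa$ in the space of $L$-jets of $\bC^n$.
\end{lemma}

\begin{proof}
The $L$-jets of the given type have codimension $\sum m_i$ among those of $W$.
Along them the Jacobian of $\varphi\circ\nu$ has order $k:=a+\kappa-\sum m_i$,
which is thus an integer. In local coordinates, the Jacobian matrix along an arc
has a kernel of dimension $k$ on $(\bC[z]/z^k)^n$. For large $L$, adding
$z^{L+1-k}$ times an element of this kernel changes neither the type nor the
$L$-jet of the image. So the fibres have dimension at least $k$.
\end{proof}

\begin{lemma}\label{lem:main}
There are numbers $a_+$ and $a_-$, each a positive integral multiple of the log
discrepancy of a divisor over $X$ with centre $x$, such that
\[
a_\pm\equiv\pm\alpha\pmod\bZ,\qquad a_++a_-\le n+\dim_xZ.
\]
\end{lemma}

\begin{proof}
Identify $A_s$ with the curve $C_s:=\{zw=s\}$ in the unit bidisc, and let $f_s$
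be given by Lemma \ref{lem:annulus}. The Laurent expansion exhibits
$\varphi\circ f_s$ as the restriction of a map $P_s$ on the bidisc, the sum of a
power series in $z$ and one in $w$ with bounded coefficients. Along a sequence
$s\to0$, the $P_s$ converge to some $P_0$ with $P_0(0)=0$. The $f_s$ converge on
the two axes of $C_0$ to discs $f_+$ and $f_-$, which send the origin to $x$ and
are not contained in $V$.

Put $t:=z+w$. Each function on $C_s$ is written uniquely as $F_0(t)+F_1(t)z$
near the origin. Let $N_s(t)$ be the norm of $h\circ P_s$ for the double cover
$t$ of $C_s$. We restrict to $|t|\le\rho$, where $\rho$ is so small that $N_0$
vanishes only at $t=0$, say to order $e$. Take $L$ as in Lemma \ref{lem:jet} for
all types with $m_i\le e$, and set $M:=(e+1)(L+1)$. Let $\Lambda$ be the space,
of dimension $2nM$, of the maps $F_0(t)+F_1(t)z$ to $\bC^n$ with $F_0$ and $F_1$
polynomials of degree less than $M$.

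For $(s,b)$ near the origin of $\bC\times\Lambda$, the map $P_0+b$ has a unique
lift to $X$ close to $f_\pm$ over the part $\rho/2\le|t|\le\rho$ of $C_s$. Let
$\cM$ be the set of $(s,b)$ for which this lift extends over $|t|\le\rho$. This
means that, for each coordinate function on $X$, the two coefficient functions
of $t$ have no negative Laurent terms. So $\cM$ is a closed analytic subset, and
it carries a holomorphic family of maps $f\colon C_s\to X$. We call a point of
$\cM$ \textit{free} if $s\neq0$ and the image lies in $X_\reg$. The other points
form an analytic subset. By the argument principle, $h\circ\varphi\circ f$ has
$e$ zeros, and $J^r\circ f$ has a constant number $r\kappa_0$ of zeros. For
$s=0$ they are counted on the normalisation.

The origin of $\cM$ is a limit of free points. Indeed, divide the coefficient
functions of $(P_s-P_0)|_{C_s}$ by $N_s$. The remainders form an element
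$b_s\in\Lambda$ with $b_s\to0$, and
\[
|P_0+b_s-P_s|\le o(1)\,|h\circ P_s|\qquad\textrm{on }C_s.
\]
Away from the zeros of $h\circ P_s$, the segment from $P_s$ to $P_0+b_s$ avoids
$\{h=0\}$, and we can lift it starting from $f_s$. The resulting lift of
$P_0+b_s$ extends over the zeros, where it agrees with $f_s$ since $\varphi$ is
finite. Hence $(s,b_s)$ is free.

At a free point, $\cM$ has dimension at least $1+2nM-\kappa_0$. To see this,
take a small closed disc around each zero $z_j$ of $h\circ\varphi\circ f$.
Consider the Banach manifolds of maps from this disc to $X_\reg$ and to $\bC^n$
which are continuous, and holomorphic in the interior. The differential at $f$
of composition with $\varphi$ is injective, with cokernel of dimension
$\ord_{z_j}(J\circ f)$. The image of a neighbourhood of $f$ is thus a
submanifold of that codimension. Requiring $P_0+b$ to restrict into these
submanifolds imposes $\kappa_0$ equations in all. Their nearby solutions belong
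to $\cM$, because $\varphi$ is \'etale along the rest of the curve.

Consequently the germ of $\cM$ at the origin has an irreducible component $\cM'$
of dimension at least $1+2nM-\kappa_0$ in which free points are dense. Consider
a point of $\cM'\cap\{s=0\}$. Let $(a_\pm,\kappa_\pm)$ be the numbers attached
to the two branches at the node, and $(a^{(j)},\kappa^{(j)})$ those attached to
the other zeros $z_j$ of $h\circ\varphi\circ f$. Then
$\kappa_0=\kappa_++\kappa_-+\sum\kappa^{(j)}$. A small loop around $z_j$ is
contractible in $X_\reg$, since nearby free maps fill it. Hence $\kappa^{(j)}$
is an integer, and $a^{(j)}$ is a positive integer by Lemma \ref{lem:jet}. For
the same reason, small loops around the node on the two branches have
monodromies $g^{\pm1}$. So the node maps into $Z$. As
$g^*J=e^{-2\pi i\alpha}J$, we also get
$a_\pm\equiv-\kappa_\pm\equiv\pm\alpha$ modulo $\bZ$.

Using a system of parameters of $Z$ at $x$, we see that the locus $\cN$ in
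$\cM'\cap\{s=0\}$ where the node maps to $x$ satisfies
\[
\dim\cN\ge2nM-\kappa_0-\dim_xZ.
\]
On the other hand, only finitely many collections of types occur on $\cN$. By
the choice of $M$, the space $\Lambda$ surjects onto the $L$-jets at the node
and at the $z_j$ simultaneously. The jets at the node form a subspace of
codimension $n$ in the space of pairs of jets, and each $z_j$ has one degree of
freedom. By Lemma \ref{lem:jet}, some collection of types occurring on $\cN$
satisfies
\[
\dim\cN\le2nM-(a_++\kappa_++a_-+\kappa_--n)-\sum_j(a^{(j)}+\kappa^{(j)}-1).
\]
Since $a^{(j)}\ge1$, the two inequalities give $a_++a_-\le n+\dim_xZ$. The type
of each branch has $m_i>0$ for some $E_i$ over $x$. The monomial valuation with
weights $(m_i)$ is therefore a multiple of the order along a divisor with centre
$x$, and $a_\pm$ is the same multiple of its log discrepancy.
\end{proof}

We can now deduce the theorem. Note that $a_\pm\ge\mld_xX$ in Lemma
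\ref{lem:main}, and that $\mld_xX\in\frac1r\bZ$.

For (1), let $Y$ be the index-one cover. Every non-zero class in
$\frac1r\bZ/\bZ$ is the class $\alpha$ of some $g\neq1$, and then
$\dim_xZ\le d$. Put $\mu:=(n+d-1)/2$, so that $a_++a_-\le2\mu+1$, and let
$\beta$ be the least element of $\frac1r\bZ$ greater than $\mu$. Suppose that
$\beta$ is an integer. Then $r=2$ and $\mu\equiv1/2$, and the class
$\alpha=1/2$ gives $a_\pm\ge\mu+1$, a contradiction. So we may take
$\alpha\equiv\beta$. As $a_-\equiv2\mu-\beta$ and $a_->\mu>2\mu-\beta$, we have
$a_-\ge2\mu+1-\beta$. Thus $\beta\le\mld_xX\le a_+\le\beta$, as required.

For (2), recall that the singular locus of a terminal variety has dimension at
most $n-3$. Let $Y$ be any cover as above and $g\neq1$. Then
$a_++a_-\le2n-3$. If $\alpha$ were zero, $a_\pm$ would be integers greater than
$n-2$, which is impossible. Hence the Galois group acts faithfully on $\omega$,
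and $Y$ is the index-one cover. This determines the fundamental group. The
cyclic cover attached to a $\bQ$-Cartier Weil divisor is then dominated by the
index-one cover, whose eigensheaves are the $\cO_X(jK_X)$. This proves the
assertion on divisors. If $r=1$, then $\mld_xX$ is an integer, and it is at most
$n$ by Lemma \ref{lem:main} for $g=1$. If $r>1$, take $\alpha=j/r$ with
$0<j<r$. Then $a_+\ge n-2+j/r$ and $a_-\ge n-1-j/r$, so both are equalities.
Since $a_+<2\mld_xX$, the number $a_+$ is itself the log discrepancy of a
divisor. The case $j=1$ gives $\mld_xX=n-2+1/r$.

For (3), let $E$ compute $\mld_x(X,B)>n-2+\epsilon$. Take a small
$\bQ$-factorialisation $X'\to X$ by \cite{BCHM10}, and a closed point $x'$ in
the centre of $E$ on $X'$. Then $X'$ is terminal and
$\mld_{x'}X'>n-2+\epsilon$. By (2), there is a positive integer
$r'\le\max\{1,1/\epsilon\}$ such that $r'$ times any Weil divisor is Cartier at
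$x'$. Near $x'$, the transform of $B$ is thus a combination of effective Cartier
divisors with coefficients in $\frac1{r'}I$. By \cite{N16}, the log
discrepancies of log canonical pairs of fixed dimension and fixed index, whose
boundary is an $\bR$-ideal with exponents in a fixed finite set, have no
accumulation point in $\bR$. As $a_E(X,B)\le\mld_xX\le n$, only finitely many
values occur. This finishes the proof of the theorem.

\end{document}
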